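\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb F}
\newcommand{\cF}{\mathcal F}
\newcommand{\NC}{\mathsf{NC}}
\newcommand{\tO}{\tilde O}
\newcommand{\tOm}{\tilde\Omega}
\newcommand{\tr}{\tilde\rho}
\DeclareMathOperator*{\E}{\mathbf E}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\acc}{acc}

\title{Bounded Independence Fools Interactive Proofs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In an interactive proof of proximity (IPP), a verifier makes $q$ queries to an
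$n$-bit input and exchanges $c$ bits with an untrusted prover. Every language in
$\NC$ has an IPP with polylogarithmically many rounds and $qc=\tO(n)$. This
trade-off was known to be necessary only under cryptographic assumptions. We
prove that it is necessary unconditionally.

Our approach is to regard the verifiers of a given cost as a \emph{bounded class
of distinguishers}, and to measure distance between distributions on inputs by
the advantage of this class. We show that under this one-sided \emph{fooling
distance}, every distribution with enough independence is close to uniform. This
has the following consequences, all of which allow private coins.
\begin{enumerate}
\item For an explicit linear code and a constant proximity parameter, every IPP
with polylogarithmically many rounds has $qc=\tOm(n)$.
\item For every proximity parameter $\eps\le 1/40$, there is an explicit language
whose IPPs with $\tO(1/\eps)$ queries need $\tOm(\eps n)$ communication, however
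many rounds they use. This is also tight.
\item For an explicit property of distributions on $N$ elements, statistically
sound verification with $\tO(\sqrt N)$ samples needs $\tOm(N)$ communication.
\end{enumerate}
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Interactive proofs of proximity \cite{EKR04,RVW13} let a verifier who can read
only a small part of an input check, with untrusted help, that the input is close
to having some property. The central positive result is due to Rothblum, Vadhan
and Wigderson \cite{RVW13}, as sharpened by Rothblum and Rothblum \cite{RR20}:
for every language in logspace-uniform $\NC$ and every proximity parameter $\eps$,
there is a protocol with $\tO(1/\eps)$ queries, $\tO(\eps n)$ communication and
polylogarithmically many rounds. For a constant proximity parameter, one may run
this protocol with any smaller $\eps$ and obtain the whole trade-off $qc=\tO(n)$.
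Here and below, tildes hide polylogarithmic factors in the input length.

Two kinds of evidence suggest that this cannot be improved. The first is
\emph{conditional}: Kalai and Rothblum \cite{KR15} showed that the parameters are
close to optimal if sufficiently strong cryptographic pseudorandom generators
exist. The second is \emph{unconditional but far from tight}. The bounds of
\cite{RVW13,GR17} deteriorate quickly with the number of rounds. Recently,
Bouland, Huang, Natarajan, Shalit and Tal \cite{BHN26} ruled out interactive
proofs of polylogarithmic cost for Forrelation, and Wood \cite{Woo26} proved an
IPP lower bound for a property derived from Forrelation. However, Forrelation can
be solved with $O(\sqrt n)$ queries and no prover \cite{AA15}, so it cannot show
that $qc=\tOm(n)$ is needed.

Is the trade-off necessary without any assumption? To our knowledge this has been
open since \cite{RVW13}. We show that it is, already for the following task.

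\begin{example}\label{ex:rs}
A verifier has query access to a table of values over a finite field. It wants to
be convinced that the table is close to a Reed--Solomon codeword of rate $1/2$.
A random codeword looks exactly like a random table to anyone who reads at most
half of the entries. The question is how much a prover must say to make up for
this.
\end{example}

\begin{definition}[Interactive proof of proximity]
A \emph{$(q,c,r)$-verifier} $V$ has private coins, makes at most $q$ adaptive
queries to an input $x$, and interacts with a prover for $r$ rounds, in which at
most $c$ bits are exchanged. Its \emph{value} $\val(x)$ is the largest probability
with which a prover who knows $x$ can make it accept. We call $V$ an
\emph{$\eps$-IPP} for $L\subseteq\bits^n$ if the following hold.
\begin{itemize}
\item \textbf{(Completeness)} If $x\in L$, then $\val(x)\ge 2/3$.
\item \textbf{(Soundness)} If $x$ differs from every member of $L$ in more than
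$\eps n$ positions, then $\val(x)\le 1/3$.
\end{itemize}
We place no bound on the running time of either party.
\end{definition}

A related viewpoint appears in the work of Bun, Desai and Ferreira Pinto Jr.\ \cite{BDF26}.
They compare distributions through a bounded class $\cF$ of distinguishers, call
the resulting metric \emph{fooling distance}, and obtain lower bounds for
verification of learning algorithms by converting a verification protocol into a
test for this metric. Our results on proofs of proximity can be stated in similar terms. Here the
distributions are over \emph{inputs}, and the distinguishers are the value
functions of cheap verifiers. Proof systems are not closed under complement, so
the relevant quantity is one-sided:
\[
\dist^+_{\cF}(X,Y):=\sup_{f\in\cF}\big(\E f(X)-\E f(Y)\big).
\]
In Example~\ref{ex:rs}, a random codeword and a random table are at total
variation distance almost $1$, and an IPP would separate them in $\dist^+_\cF$.
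We show that they are close in $\dist^+_\cF$, using nothing about the code except
its bounded independence. The terminology comes from \cite{BDF26}; the tools for
bounding the distance are different. Our results fall into three groups.

\begin{enumerate}
\item \textbf{The optimal trade-off} (Section~\ref{sec:intro-few}). For protocols
with few rounds, $\tO(qc)$-wise independence suffices. The main tool is a
switching lemma for the value of a game.
\item \textbf{Any number of rounds} (Section~\ref{sec:intro-any}). With no bound
on rounds, $\tO((c+q)q^{3/2})$-wise independence suffices. This is enough to show
that the theorem of \cite{RVW13,RR20} is optimal for each $\eps$.
\item \textbf{Verifying distributions} (Section~\ref{sec:intro-dist}). The second
method extends to verifiers who see samples instead of making queries.
\end{enumerate}

Throughout, $U$ is a uniformly random input and $C$ denotes a sufficiently large
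absolute constant. The languages $L_\eps$, defined in Section~\ref{sec:codes}, are
binary linear codes built from Reed--Solomon codes. They belong to
logspace-uniform $\NC$.

\subsection{The optimal trade-off}\label{sec:intro-few}

\begin{theorem}[Fooling protocols with few rounds]\label{thm:few}
Let $X$ be $t$-wise independent on $\bits^n$, with $t\ge C\,r^7 qc\log^{10}n$.
Then every $(q,c,r)$-verifier satisfies
\[
\Pr[\val(X)\ge 2/3]\le\Pr[\val(U)>1/3]+1/10 .
\]
\end{theorem}

\begin{theorem}[The trade-off is necessary]\label{thm:main}
Every $(1/40)$-IPP for $L_{1/40}$ with $q$ queries, $c$ bits of communication and
$r$ rounds has $qc=\Omega\big(n/(r^7\log^{11}n)\big)$.
\end{theorem}

For polylogarithmic $r$, this matches \cite{RR20} up to polylogarithmic factors
along the entire trade-off. For $r=n^{o(1)}$ it gives $qc\ge n^{1-o(1)}$.

\paragraph*{Proof idea.}
We turn the protocol into a dispute in which a challenger tries to refute the
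prover's claims about the value. A winning strategy for the challenger is a flow.
It solves a system of \emph{linear} equations whose coefficients are low-degree
polynomials in the input, and the system has no solution when the prover can win.
If the flow has exponentially small Fourier tails under $U$, then its truncation
almost solves the system. This last assertion concerns the mean square of
low-degree polynomials, so it remains true under $X$.

To get small tails, we show that after a random restriction with about $n/q$ free
variables, a shallow decision tree \emph{estimates} the value of every subgame
that the challenger examines. Only one restriction is used for all rounds. Applying
H\aa stad's lemma layer by layer would instead cost a factor of about $c$ per
round.

\paragraph*{Relation to earlier techniques.}
Passing from a switching lemma to Fourier tails is due to Linial, Mansour and
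Nisan \cite{LMN93}. Multiplying an $L_2$ approximator by an exact low-degree
polynomial is the device behind the theorems that bounded independence fools DNFs
and $\mathsf{AC}^0$ \cite{Baz09,Raz09,Bra10}. Our flows are negative witnesses of
a span program \cite{KW93} for a refereed game \cite{FK97}. The switching lemma
uses Razborov's encoding method \cite{Raz95} for H\aa stad's lemma \cite{Has86},
with fragments in the spirit of Park and Pham \cite{PP24}. The new difficulty is
that a strategy may depend slightly on \emph{every} variable, so that ``the first
surviving term'' is no longer stable under encoding. We deal with this by
randomizing both the decision tree and the decoder.

\subsection{Any number of rounds}\label{sec:intro-any}

\begin{theorem}[Fooling all protocols]\label{thm:any}
Let $X$ be $t$-wise independent on $\bits^n$, with
$t\ge C(c+q)\big(q\log(c+q)\big)^{3/2}$. Then every verifier with $q$ queries and
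$c$ bits of communication satisfies $\E\val(X)\le\E\val(U)+1/10$.
\end{theorem}

\begin{theorem}[Optimality for each proximity parameter]\label{thm:eps}
Let $\eps\le 1/40$. Every $\eps$-IPP for $L_\eps$, with any number of rounds,
satisfies
\[
(c+\bar q)\,\bar q^{\,3/2}=\Omega\big(\eps n/\log^{5/2}n\big),
\qquad\text{where }\bar q:=1+\eps q .
\]
In particular, if $q=\tO(1/\eps)$ and $c\ge1$, then $c=\tOm(\eps n)$.
\end{theorem}

\paragraph*{Proof idea.}
The statement ``no prover wins with probability more than $\val(y)$'' has a
certificate consisting of linear identities and of bounded functions of $y$ that
must be nonnegative. We add a little noise, which the verifier does not notice,
and truncate each function to low degree. The identities survive. The main lemma
says that nonnegativity approximately survives too, on all but an exponentially
small part of \emph{any} distribution with enough independence.

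Certificates of this kind are standard in stochastic control \cite{BSS10}, and
combining bounded independence with noise goes back to work such as \cite{HLV18}.
The exponent $3/2$ comes from an $L_4$ approximation bound of a type developed by
Mendel and Naor \cite{MN14} and Eskenazis and Ivanisvili \cite{EI20}.

\subsection{Verifying properties of distributions}\label{sec:intro-dist}

In the model of Chiesa and Gur \cite{CG18}, the input is a distribution on $[N]$,
the verifier draws $s$ samples, and distance is total variation. Any property can
be verified with $O(\sqrt N)$ samples if the prover sends the whole distribution
and the verifier runs an identity test. The verification protocols of \cite{BDF26}
follow the same plan. Herman and Rothblum showed that $\tO(\sqrt N)$ samples
\emph{and} communication suffice for label-invariant properties \cite{HR22}, and
for all efficiently approximable properties if soundness is only computational
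\cite{HR25}. With statistical soundness, their protocol for properties approximable
in $\NC$ costs $N^{1-a}$ for a constant $a<0.1$ \cite{HR24}. We show that such a
gap must exist.

\begin{theorem}\label{thm:dist}
For every constant $\alpha\in(0,1)$ there is a property $\Pi$ of distributions on
$[N]$ with the following features. The distance of an explicitly given
distribution from $\Pi$ can be approximated within $\alpha$ in logspace-uniform
$\NC$. Every interactive proof for $\Pi$ with proximity parameter $1/20$,
$s\ge\sqrt N$ samples and $c$ bits of communication satisfies
\[
(c+s)\big(s/\sqrt N\big)^{3/2}=\tOm(N).
\]
Thus $s=\tO(\sqrt N)$ forces $c=\tOm(N)$, and $\max\{s,c\}=\tOm(N^{0.7})$ always.
\end{theorem}

\subsection{Discussion}

\paragraph*{Value functions as distinguishers.}
The proof of \cite{BHN26} smooths the value function and bounds its first two
derivatives, which suits input distributions with small pairwise correlations. We
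do not use that analysis. Our hypothesis is bounded independence alone, so our
arguments apply to every linear code with nearly linear dual distance and rate
bounded away from $1$.

\paragraph*{Future work.}
One regime remains in which our bounds are not tight. For constant $\eps$ and
polynomially many rounds, Theorem~\ref{thm:eps} gives $\max\{q,c\}=\tOm(n^{2/5})$,
against the upper bound $\tO(n^{1/2})$. Removing the dependence on $r$ from
Theorem~\ref{thm:few} would close this gap. We also make no claim that the exponent
$0.7$ in Theorem~\ref{thm:dist} is optimal.

\paragraph*{Organization.}
Section~\ref{sec:prelim} fixes notation and defines the hard languages.
Section~\ref{sec:switch} proves the switching lemma, and Section~\ref{sec:few}
deduces Theorems~\ref{thm:few} and~\ref{thm:main}. Section~\ref{sec:any}, which is
independent of those two sections, proves Theorems~\ref{thm:any}
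and~\ref{thm:eps}. Section~\ref{sec:dist} proves Theorem~\ref{thm:dist}.

\section{Preliminaries}\label{sec:prelim}

We take $n\ge2$ and $q,c,r\ge1$. In each round the verifier speaks first. Message
lengths are fixed in advance, and the coins range over a finite probability space.
Provers may be taken to be deterministic. Logarithms are to base $2$.

\subsection{Degree, noise and independence}

Let $\Sigma$ be a finite alphabet. Norms and expectations of functions on
$\Sigma^n$ refer to the uniform distribution. A function has \emph{degree at most
$d$} if it is a sum of functions that each depend on at most $d$ coordinates. We
write $f^{\le d}$ for the orthogonal projection of $f$ onto these functions,
$f^{>d}:=f-f^{\le d}$ and $f^{=d}:=f^{\le d}-f^{\le d-1}$. A decision tree of depth
$q$ has degree at most $q$.

Let $E_i$ average over coordinate $i$, let $\mathcal L:=\sum_i(I-E_i)$, and let
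$T_\gamma:=e^{-\gamma\mathcal L}$. Then $T_\gamma f=\sum_k e^{-\gamma k}f^{=k}$.
For real $\gamma\ge0$, the value $T_\gamma f(x)$ is the mean of $f$ at a
\emph{$\gamma$-noisy copy} of $x$, in which each coordinate is independently
resampled with probability $1-e^{-\gamma}\le\gamma$.

We call $X$ \emph{$t$-wise independent} if any set of at most $t$ of its
coordinates is uniformly distributed. We use this only through the following fact.

\begin{fact}\label{fact:ind}
If $X$ is $t$-wise independent and $f$ has degree at most $t/2$, then
$\E f(X)=\E f$ and $\E f(X)^2=\|f\|_2^2$.
\end{fact}

\subsection{The hard languages}\label{sec:codes}

For $m=w2^w$, let $\mathcal C_m\subseteq\bits^m$ be the Reed--Solomon code over
$\F_{2^w}$ of length $2^w$ and dimension $2^{w-1}$, with symbols written in binary.
A random codeword is $2^{w-1}$-wise independent, and $2^{w-1}=\Omega(m/\log m)$.
Since $|\mathcal C_m|=2^{m/2}$ and a Hamming ball of radius $m/10$ has at most
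$2^{0.47m}$ points, a uniform string is within distance $m/10$ of $\mathcal C_m$
with probability at most $2^{-0.03m}$.

Given $n$ and $2/n\le\eps\le1/40$, let $m$ be the least number of the form $w2^w$
with $m\ge10\eps n$. Then $m\le40\eps n\le n$. Divide the input into $m$ blocks of
length $b:=\lfloor n/m\rfloor$, ignoring leftover bits. Let $z(x)\in\bits^m$ list
the parities of the blocks, and define
\[
L_\eps:=\{x\in\bits^n: z(x)\in\mathcal C_m\}.
\]
(For $\eps<2/n$ our bounds are trivial, and $L_\eps$ may be arbitrary.) Membership
is an explicit system of linear equations, so $L_\eps$ is in logspace-uniform $\NC$
when $\eps$ is logspace computable. If $z(x)$ is at distance more than $m/10$ from
$\mathcal C_m$, then $x$ is at distance more than $\eps n$ from $L_\eps$.

\section{A Switching Lemma for Values of Games}\label{sec:switch}

A \emph{restriction} is an element $\rho\in\{0,1,*\}^n$. A \emph{fragment} of
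$\rho$ is an assignment $f$ of bits to some of its stars. We write $|f|$ for the
number of bits assigned and $\rho f$ for the resulting restriction.

\begin{definition}[Local function]\label{def:local}
A function $R:\{0,1,*\}^n\to[0,1]$ is \emph{$q$-local} if the following hold for
every $\rho$.
\begin{enumerate}
\item $R(\rho f)\ge R(\rho)$ for every fragment $f$ of $\rho$.
\item There are weights $\lambda_1,\dots,\lambda_n\ge0$ of total at most $q$ such
that replacing any set $H$ of coordinates of $\rho$ by stars decreases $R$ by at
most $\lambda(H):=\sum_{u\in H}\lambda_u$.
\end{enumerate}
\end{definition}

In our application, $R(\rho)$ is the value of a game in which reading a star counts
as a loss, and $\lambda_u$ is the probability of reading coordinate $u$.

\subsection{The decision tree}

Fix an accuracy $\eta\in(0,1)$ and set
\[
\ell:=\lceil\log(2n+1)\rceil,\qquad I:=2\ell^2,\qquad
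\delta:=\frac{\eta}{I(\ell+2)} .
\]
Define scales by $k_0:=0$ and $k_{i+1}:=k_i+\lfloor k_i/\ell\rfloor+1$. Since
$k_{i+1}\ge(1+1/\ell)k_i$, we have $k_I\ge n$. Let $R_k(\rho)$ be the maximum of
$R(\rho f)$ over fragments with $|f|\le k$, and let
\[
F_\rho(i,\theta):=\{f\text{ a fragment of }\rho:\ |f|\le k_{i+1},\
R(\rho f)\ge\theta\}.
\]

\begin{lemma}\label{lem:window}
If $R_n(\rho)>R(\rho)+\eta$, then there are $0\le i<I$ and a multiple
$\theta\in(0,1]$ of $\delta$ such that $F_\rho(i,\theta)$ is nonempty,
\begin{equation}\label{eq:window}
R_{k_i}(\rho)<\theta-\delta,\qquad\text{and}\qquad
|F_\rho(i,\theta-\delta)|\le2^{k_{i+1}}|F_\rho(i,\theta)| .
\end{equation}
Every $f\in F_\rho(i,\theta)$ has $|f|>k_i$, and hence $k_{i+1}+1\le2|f|$.
\end{lemma}

\begin{proof}
Some $i<I$ has $R_{k_{i+1}}(\rho)-R_{k_i}(\rho)>\eta/I=(\ell+2)\delta$. Let
$\theta_0$ be $R_{k_{i+1}}(\rho)$ rounded down to a multiple of $\delta$, and let
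$\theta_j:=\theta_0-j\delta$. The sets $F_\rho(i,\theta_j)$, for $0\le j\le\ell$,
are nonempty and increasing, and have size at most
$(2n+1)^{k_{i+1}}\le2^{\ell k_{i+1}}$. So for some $j<\ell$, the step from
$\theta_j$ to $\theta_{j+1}$ multiplies the size by at most $2^{k_{i+1}}$. Take
$\theta:=\theta_j$. Then
$\theta-\delta\ge R_{k_{i+1}}(\rho)-(\ell+1)\delta>R_{k_i}(\rho)$. The last claim
follows from this and $k_{i+1}\le2k_i+1$.
\end{proof}

Suppose $\rho$ is consistent with an input $y\in\bits^n$. To \emph{refine $\rho$
for $R$}, repeat the following \emph{step} while $R_n(\rho)>R(\rho)+\eta$.
\begin{enumerate}
\item Take the first pair $(i,\theta)$ satisfying Lemma~\ref{lem:window}.
\item Draw $f$ uniformly from $F_\rho(i,\theta)$.
\item Query $y$ on the coordinates assigned by $f$, and write the answers in
$\rho$.
\end{enumerate}
At termination,
\begin{equation}\label{eq:estimate}
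R(\rho)\le R(y)\le R(\rho)+\eta,
\end{equation}
and this remains true if $\rho$ is later refined for other functions.

\subsection{Bounding the depth}

\begin{lemma}[Switching lemma]\label{lem:switch}
Let $R^1,\dots,R^m$ be $q$-local, and let
\[
p:=\frac{\delta^2}{27648\,Iq}=\Theta\Big(\frac{\eta^2}{q\log^8n}\Big).
\]
Let $y$ be uniform, and let $J\subseteq[n]$ contain each coordinate independently
with probability $p$. Start from $y$ with the coordinates in $J$ starred, and
refine for $R^1,\dots,R^m$ in turn. For every integer $\Lambda\ge0$, the
probability of making more than $\Lambda$ queries is at most $6^m2^{-\Lambda}$.
\end{lemma}

\begin{proof}
A \emph{history} $\mathcal H$ consists of the initial restriction $\rho_1$ and, for
each step $j$, the index $a_j$ of the current function, the fragment $f_j$, and the
answers. Let $\rho_j$ be the restriction before step $j$, and let $F_j$ be the set
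from which $f_j$ is drawn. Put $s_j:=|f_j|$ and $s:=\sum_js_j$. The fragments assign
disjoint sets of coordinates, so we may encode $\mathcal H$ by
$\rho^*:=\rho_1f_1f_2\cdots$. Let $\mu$ be the law of the initial restriction.
Since $\rho^*$ has $s$ fewer stars than $\rho_1$,
\begin{equation}\label{eq:history}
\Pr[\mathcal H]=\mu(\rho_1)\,G(\mathcal H)\le(4p)^s\mu(\rho^*)\,G(\mathcal H),
\qquad G(\mathcal H):=\prod_j\frac{2^{-s_j}}{|F_j|}.
\end{equation}
We will give a randomized decoder that, on input $(\rho^*,s)$, outputs
$\mathcal H$ with probability at least $6^{-m}(8p)^sG(\mathcal H)$. For a fixed
input, its output probabilities sum to at most $1$. By \eqref{eq:history}, the
histories with $s$ queries then have total probability at most $6^m2^{-s}$. Summing
over $s>\Lambda$ proves the lemma.

\textbf{The decoder.} It maintains a restriction $\tr$, initially $\rho^*$, an index
$a$, initially $1$, and a pair $(i,\theta)$. Write $R:=R^a$. To \emph{probe} a
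fragment $g$ of $\tr$, it takes the weights $\lambda$ of $R$ at $\tr g$, picks
coordinate $u$ with probability $\lambda_u/q$, and stars $u$ in $\tr$. With the
leftover probability it aborts. The decoder repeatedly performs one of the
following six moves, chosen uniformly, and aborts if the move is impossible.
\begin{enumerate}
\item Increase $a$ by one.
\item Choose $0\le i<I$ and a multiple $\theta\in(0,1]$ of $\delta$ uniformly.
\item Probe the first fragment $g$ of $\tr$ with $|g|\le k_i$ and
$R(\tr g)\ge\theta$.
\item Star a uniformly random coordinate of $\tr$.
\item Probe a uniformly random $g\in F_{\tr}(i,\theta)$.
\item Draw $g\in F_{\tr}(i,\theta)$ uniformly, and draw uniformly random answers on
its coordinates. Record $a$, $g$ and the answers as the next step, and write the
answers in $\tr$.
\end{enumerate}
It stops when the recorded fragments have total size $s$. It outputs the records,
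together with the restriction obtained from $\rho^*$ by starring the recorded
coordinates.

\textbf{A successful run.} We describe runs that output $\mathcal H$ and maintain
the following invariant. While step $j$ is being decoded, $\tr$ equals $\rho_j$,
except that a set $H$ of \emph{hidden} coordinates is still set as in $\rho^*$. The
set $H$ is contained in the coordinates of $f_j,f_{j+1},\dots$. Initially $|H|=s$.
By $q$-locality, for every fragment $g$ of $\tr$,
\begin{equation}\label{eq:probe}
R(\tr g)\ge\theta\ \text{ and }\ R(\rho_jg)<\theta-\delta
\quad\Longrightarrow\quad
\Pr[\text{probing $g$ stars an element of }H]\ge\delta/q .
\end{equation}
Step $j$ is decoded as follows. Moves 1 and 2 set $a=a_j$ and select the pair
$(i,\theta)$ used at that step. Move 2 succeeds with probability at least
$\delta/I$. Then there are four phases.

First, suppose at most $k_i$ coordinates of $f_j$ are outside $H$. Let $g_0$ be the
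part of $f_j$ outside $H$. Then $\tr g_0$ extends $\rho_jf_j$, so
$R(\tr g_0)\ge\theta$ and move 3 is possible. The fragment $g$ that it chooses has
$R(\rho_jg)\le R_{k_i}(\rho_j)<\theta-\delta$. By \eqref{eq:probe}, the move removes
an element of $H$ with probability at least $\delta/q$. Repeat until more than
$k_i$ coordinates of $f_j$ are outside $H$.

Second, at most $k_{i+1}-k_i-1\le s_j/\ell$ coordinates of $f_j$ remain hidden.
Guess them by move 4. This succeeds with probability at least
$n^{-s_j/\ell}\ge2^{-s_j}$. From now on $f_j$ is a fragment of $\tr$, and
$f_j\in F_{\tr}(i,\theta)$ by monotonicity.

Third, suppose $|F_{\tr}(i,\theta)|>2|F_{\rho_j}(i,\theta-\delta)|$. Then at least
half of the members $g$ of $F_{\tr}(i,\theta)$ have $R(\rho_jg)<\theta-\delta$. By
\eqref{eq:probe}, move 5 removes an element of $H$ with probability at least
$\delta/(2q)$. Repeat until the inequality fails, which happens at the latest when
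$H$ is empty.

Fourth, Lemma~\ref{lem:window} now gives
$|F_{\tr}(i,\theta)|\le2^{k_{i+1}+1}|F_j|\le4^{s_j}|F_j|$. So move 6 records $f_j$
and the correct answers with probability at least $4^{-s_j}2^{-s_j}/|F_j|$. This
restores the invariant for step $j+1$.

\textbf{Its probability.} Moves 3, 4 and 5 each remove an element of $H$, so
together they occur at most $s$ times. Moves 2 and 6 occur at most $s$ times each,
and move 1 at most $m$ times. At every point the required move is selected with
probability $1/6$. Whichever hidden coordinates the probes find, the product of the
conditional success probabilities is therefore at least
\[
6^{-m-3s}\Big(\frac\delta I\Big)^s\Big(\frac\delta{2q}\Big)^s
2^{-s}\,4^{-s}\,G(\mathcal H)=6^{-m}(8p)^sG(\mathcal H). \qedhere
\]
\end{proof}

\section{Protocols with Few Rounds}\label{sec:few}

\begin{definition}[Game]
An \emph{$(h,M,c,q)$-game} is a tree in which each root-to-leaf path passes through
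$h$ chance nodes and $h$ prover nodes, alternately. Each chance node has $M$
children. Along each path, the product of the fan-outs of the prover nodes is at
most $2^c$. Each leaf carries a Boolean decision tree of depth at most $q$. The
value $v_\tau(y)$ of a node $\tau$ is the output of its decision tree at a leaf, the
average over the children at a chance node, and the maximum at a prover node. We
write $v$ for the value of the root.
\end{definition}

\subsection{From verifiers to games}

We first remove private coins. This is a form of the Goldwasser--Sipser
transformation \cite{GS86}, with exponential random variables in place of hashing.
The first step follows Newman \cite{New91}.

\begin{lemma}\label{lem:normal}
Let $V$ be a $(q,c,r)$-verifier with $c,r\le n$, and let $X$ be any random input.
There is an $(h,M,c',q')$-game with
\[
h=r+1,\qquad M=O(r^3c\log n),\qquad c'=O(rc\log n),\qquad q'=O(rq),
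\]
such that
\[
\Pr[\val(X)\ge2/3,\ v(X)<0.8]+\Pr[\val(U)\le1/3,\ v(U)>0.2]\le0.01 .
\]
\end{lemma}

\begin{proof}
For a complete transcript $\tau$, let $w_\tau(y)$ be the probability that $V$, when
given the prover's messages in $\tau$, sends its own messages in $\tau$ and
accepts. Then $\val(y)$ is obtained from these numbers by summing over the
verifier's messages and maximizing over the prover's, in order.

\textbf{Few coins.} By Hoeffding's inequality and a union bound over $(\tau,y)$,
there is a multiset of $Z=O(4^c(n+c))$ coin strings on which every $w_\tau(y)$ is
approximated within $2^{-c}/100$. Using these coins changes $\val(y)$ by at most
$0.01$. Appending a sum over the coins, we get a formula with $h$ levels of sums,
each followed by a level of maxima (the last is trivial). Its leaves are decision
trees of depth $q$. Its value is at least $0.65Z$ if $\val(y)\ge2/3$, and at most
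$0.35Z$ if $\val(y)\le1/3$.

Now take the $k$-th power of this formula, with $k=O(h)$ chosen so that
$10\pi^h(7/13)^k\le0.01$. Sums and maxima over $k$-tuples commute with products of
nonnegative numbers. So the power is a formula of the same shape, whose leaves have
depth $kq$. The product of its fan-ins along any path is at most
$(2^cZ)^k\le2^{c'}$, for some $c'=\Theta(rc\log n)$. Let $w_\tau$ now denote the
value of a node of this formula, and let $w$ be the value of its root.

\textbf{Public coins.} Replace each sum node by the following exchange. Chance draws
independent exponential variables $e_b$ of mean $1$, one for each child $b$, and the
prover chooses a child. The prover also moves at the maximum nodes. Let the
\emph{score} be the value of the current node divided by the product of the
variables $e_b$ chosen so far. The prover wins if the final score is at least
$\theta:=(0.65Z)^k/10$. For a given play, this condition is either false or a
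decision tree of depth $kq$.

At a sum node $\tau$ with $w_\tau>0$, the variable $\min_b e_b/w_b$ is exponential
with rate $w_\tau$. Hence $\max_bw_b/e_b$ is distributed as $w_\tau/e$, where $e$
is exponential of mean $1$. A prover who always maximizes the score thus ends with
$w/(e_1\cdots e_h)$ for independent such $e_i$. By Markov's inequality, this prover
wins with probability at least $0.9$ when $\val(y)\ge2/3$. Conversely,
$\E e^{-1/2}=\sqrt\pi$, so for any prover the square root of the final score has
mean at most $\sqrt{\pi^hw}$. When $\val(y)\le1/3$, the prover therefore wins with
probability at most $\sqrt{\pi^hw/\theta}\le0.1$.

\textbf{Few chance moves.} Going down from the root, keep $M=Ch^2c'$ independent
samples at each chance node. The resulting tree has at most $hM^h2^{c'}$ chance
nodes. Fix $y$. At each of these nodes, the original values of the sampled children
average to within $1/(10h)$ of the original value of the node, except with
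probability $2e^{-M/(50h^2)}$. By a union bound, this holds at all of them with
probability at least $0.995$. In that case the value of the root changes by at most
$0.1$. Averaging over $y\sim X$ and $y\sim U$, some choice of samples satisfies the
lemma.
\end{proof}

\subsection{Bounded independence fools games}

\begin{lemma}\label{lem:games}
Let $X$ be $t$-wise independent, with $t\ge C\,(hM\log(2h)+c)\,h^2q\log^8n$. Then
every $(h,M,c,q)$-game satisfies
$\Pr[v(X)\ge0.8]\le\Pr[v(U)>0.2]+0.02$.
\end{lemma}

\begin{proof}
Set $\eta:=1/(10h)$. For a node $\tau$ and a restriction $\rho$, let $R_\tau(\rho)$
be the value of $\tau$ when each leaf rejects as soon as it queries a star. Then
$R_\tau(y)=v_\tau(y)$ on full inputs, and $R_\tau$ is $q$-local. Indeed, fixing
stars preserves accepting plays. For the weights, fix an optimal strategy at $\rho$
and let $\lambda_u$ be the probability that the play accepts and queries $u$.

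\textbf{The dispute.} Consider the following contest between the prover and a
\emph{challenger}. Its state is a node of the game and a \emph{claim}
$\theta\in\{0,\eta,2\eta,\dots,1\}$. It starts at the root with claim $0.8$.
\begin{itemize}
\item At a chance node, the prover lists claims $\theta_1,\dots,\theta_M$ for the
children, with average at least $\theta-\eta$. The challenger picks a child $j$,
and the claim becomes $\theta_j$.
\item At a prover node, the prover picks a child, and the claim is unchanged.
\item At a leaf, the prover wins if the claim is $0$ or the leaf accepts the input.
\end{itemize}
A \emph{position} $u$ is a partial play. There are at most
$B:=2^c\big(M(10h+1)^M\big)^h$ final positions. For each of them, the indicator
$\mathrm{win}_u(y)$ that the prover wins has degree at most $q$. If $v(x)\ge0.8$,
then the prover has a winning strategy on $x$: choose best children, and list true
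values rounded down.

\textbf{A challenger who makes few queries.} Take $p$ and $J$ as in
Lemma~\ref{lem:switch}. Let $\xi$ be a random tape, read in order, that supplies the
choices made during refinement. On input $y$, the challenger starts with $\rho$
equal to $y$ with $J$ starred, and refines it for the root. If
$R_{\rm root}(\rho)>0.2$, the challenger concedes. Otherwise, at each chance node it
refines $\rho$ for the $M$ children in order, and picks the first child $j$
maximizing $\theta_j-R_j(\rho)$.

The challenger never concedes when $v(y)\le0.2$. We claim that it wins whenever it
does not concede. By \eqref{eq:estimate}, the excess $\theta-v_\tau(y)$ starts at
$0.6-\eta$ or more. It does not decrease at a prover node. At a chance node $\tau$,
\[
\theta_j-v_j(y)\ \ge\ \theta_j-R_j(\rho)-\eta\ \ge\
\frac1M\sum_{i=1}^M\big(\theta_i-v_i(y)\big)-\eta\ \ge\ \theta-v_\tau(y)-2\eta .
\]
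So the excess at the leaf is at least $0.4-\eta>0$. Thus the claim is positive and
the leaf rejects.

\textbf{The flow.} Let $\omega_u^{J,\xi}(y)$ be $1$ if the challenger does not
concede and would make all the challenger's moves that appear in $u$. Otherwise let
it be $0$. Let $\omega_u:=\E_{J,\xi}\omega_u^{J,\xi}$. These functions take values
in $[0,1]$ and satisfy, at every input,
\begin{align}
\omega_u&=\omega_{u'}&&\text{if the prover can move from $u$ to $u'$},
\label{eq:flow1}\\
\omega_u&=\textstyle\sum_j\omega_{uj}&&\text{if the challenger moves at $u$},
\label{eq:flow2}\\
\omega_u\cdot\mathrm{win}_u&=0&&\text{if $u$ is final}.\label{eq:flow3}
\end{align}

\textbf{Fourier tails.} Fix $u$. The bit $\omega_u^{J,\xi}(y)$ is determined by
refining for a fixed sequence of at most $m:=hM+1$ functions, namely those of the
root and of the children of the chance nodes on $u$. Let $\phi^{J,\xi}(y)$ equal
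this bit if the refinement makes at most $\Lambda$ queries, and $0$ otherwise. By
Lemma~\ref{lem:switch} and Jensen's inequality,
\[
\big\|\omega_u-\E_{J,\xi}\phi^{J,\xi}\big\|_2^2\le6^m2^{-\Lambda}.
\]
Once the bits outside $J$ are fixed, $\phi^{J,\xi}$ is a decision tree of depth at
most $\Lambda$. So its Fourier coefficient at a set $S$ vanishes if
$|S\cap J|>\Lambda$. Let $D:=\lceil4\Lambda/p\rceil$. For $|S|>D$, a Chernoff bound
gives $\Pr[|S\cap J|\le\Lambda]\le2^{-\Lambda}$, and Cauchy--Schwarz then gives
\[
\Big(\E_{J,\xi}\widehat{\phi^{J,\xi}}(S)\Big)^2
\le2^{-\Lambda}\E_{J,\xi}\widehat{\phi^{J,\xi}}(S)^2 .
\]
Summing over $S$, we conclude that
$\|\omega_u^{>D}\|_2\le2\cdot6^{m/2}2^{-\Lambda/2}$. Choose
$\Lambda=O(hM\log(2h)+c)$ so that this is at most $1/(100B)$. The hypothesis on $t$
then gives $t\ge2(D+q)$.

\textbf{Passing to $X$.} Let $P_u:=\omega_u^{\le D}$. Truncation is linear, so the
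$P_u$ satisfy \eqref{eq:flow1} and \eqref{eq:flow2} at every input. For final $u$,
equation \eqref{eq:flow3} gives
$P_u\cdot\mathrm{win}_u=-\omega_u^{>D}\cdot\mathrm{win}_u$. The left side has degree
at most $D+q$, and the right side has norm at most $1/(100B)$. By
Fact~\ref{fact:ind},
\[
\E\big|P_u(X)\,\mathrm{win}_u(X)\big|\le\frac1{100B}.
\]
Let $P$ be the polynomial of the initial position, and suppose $v(x)\ge0.8$. Expand
$P(x)$ by \eqref{eq:flow1} and \eqref{eq:flow2} along the prover's winning strategy
for $x$. This writes $P(x)$ as a sum of $P_u(x)$ over distinct final positions with
$\mathrm{win}_u(x)=1$. Therefore
\[
\E\big[|P(X)|\cdot\mathbf 1[v(X)\ge0.8]\big]\le0.01 .
\]
Finally, let $a$ be the probability over $U,J,\xi$ that the challenger does not
concede, and let $b:=\Pr[v(X)<0.8]$. By Fact~\ref{fact:ind}, $\E P(X)=a$ and
$\E P(X)^2\le a$. Splitting the first expectation according to whether $v(X)<0.8$,
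\[
a\le\sqrt{ab}+0.01\le\frac{a+b}2+0.01 .
\]
Hence $\Pr[v(U)\le0.2]\le a\le b+0.02$, which is the claim.
\end{proof}

\subsection{The trade-off}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
If $t\ge n$, then $X$ is uniform and there is nothing to prove. So assume $t<n$,
which implies $c,r\le n$. Apply Lemma~\ref{lem:games} to the game from
Lemma~\ref{lem:normal}. The independence required is
\[
O\big(r^4c\log^2n\cdot r^2\cdot rq\cdot\log^8n\big)=O(r^7qc\log^{10}n),
\]
and the total error is at most $0.03$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X$ be uniform on $L_{1/40}$. Any $2^{w-1}$ blocks have independent uniform
parities, so $X$ is $t$-wise independent with $t=2^{w-1}=\Omega(n/\log n)$.
Completeness gives $\Pr[\val(X)\ge2/3]=1$. Soundness gives
$\Pr[\val(U)>1/3]\le2^{-0.03m}=o(1)$. By Theorem~\ref{thm:few},
$t<Cr^7qc\log^{10}n$.
\end{proof}

\section{Protocols with Any Number of Rounds}\label{sec:any}

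In this section the input lies in $\Sigma^n$ for an arbitrary finite alphabet
$\Sigma$, and each query reads one symbol.

\subsection{Truncation almost preserves nonnegativity}

The first lemma uses known methods \cite{LP95,MN14,EI20}. We prove it here to have
the exact form that we need.

\begin{lemma}\label{lem:l4}
Let $g:\Sigma^n\to[-1,1]$, let $\sigma\in(0,1]$ and let $D\ge0$ be an integer. There
is a real function $P$ of degree at most $D$ with
$\|T_\sigma g-P\|_4\le\exp\big(-D(\sigma/6)^{3/2}\big)$.
\end{lemma}

\begin{proof}
We first check that $T_z$ is a contraction on complex $L_4$ when
$|\arg z|\le\pi/3$. For complex $a,b$, put $d:=a-b$ and $\zeta:=b+xd$. Then
\[
(a-b)\big(\bar a|a|^2-\bar b|b|^2\big)
=\int_0^1\big(2|d|^2|\zeta|^2+d^2\bar\zeta^2\big)\,dx .
\]
The integrand is a nonnegative multiple of $2+e^{i\psi}$ for some real $\psi$, so it
lies in the sector $|\arg|\le\pi/6$. The quantity
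$\E[\mathcal Lf\cdot\bar f|f|^2]$ is a nonnegative combination of such expressions.
Thus, with $f=T_{xz}g$,
\[
\frac{d}{dx}\|f\|_4^4=-4\,\mathrm{Re}\big(z\E[\mathcal Lf\cdot\bar f|f|^2]\big)
\le0 .
\]

By duality, it suffices to bound $F(\sigma)$, where $F(z):=\E[h\,T_zg]$ and $h$ is
real with $\|h\|_{4/3}\le1$ and $h^{\le D}=0$. We have $|F|\le1$ on the sector
$|\arg z|\le\pi/3$. Also, $F$ is a polynomial in $e^{-z}$ that vanishes to order
more than $D$ at $0$. Since $\pi<2\sqrt3$, every nonzero point of the disc of radius
$e^{-2}$ equals $e^{-z}$ for some $z$ in the sector. By the Schwarz lemma,
$|F(z)|\le e^{-D(\mathrm{Re}\,z-2)}$ whenever $\mathrm{Re}\,z\ge2$. In particular,
$|F|\le e^{-D}$ on the arc $|z|=6$ of the sector.

On the two boundary rays, $\mathrm{Re}\,z^{3/2}=0$. Hence
$|F(z)\exp(D(z/6)^{3/2})|\le1$ on the boundary of the truncated sector. The maximum
principle at $z=\sigma$ completes the proof.
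\end{proof}

\begin{lemma}[Positivity]\label{lem:pos}
Let $\gamma\in(0,1]$ and $\Lambda\ge20$. Set $k:=\lceil\log(50\Lambda)\rceil$ and
$d:=2\lceil\Lambda(6k/\gamma)^{3/2}\rceil$. If $X$ is $2d$-wise independent, then
every $f:\Sigma^n\to[0,1]$ satisfies
\[
\E\max\big\{0,\,-(T_\gamma f)^{\le d}(X)-1/25\big\}\le e^{-\Lambda/2}.
\]
\end{lemma}

\begin{proof}
Let $A$ be the event $(T_\gamma f)^{\le d}(X)<-1/25$. By Cauchy--Schwarz and
Fact~\ref{fact:ind}, it suffices to show $\Pr[A]\le e^{-\Lambda}$. Suppose
otherwise. Put $\sigma:=\gamma/k$, and for $0\le j\le k$ define
\[
\Phi_j(g):=\E\big[(T_{j\sigma}g)^{\le d}(X)\ \big|\ A\big],\qquad
n_j:=\sup_{\|g\|_\infty\le1}\Phi_j(g).
\]
By Fact~\ref{fact:ind}, $|\Phi_j(g)|\le e^{\Lambda/2}\|g\|_2$. Hence
$1\le n_j\le e^{\Lambda/2}$.

We show that each application of $T_\sigma$ takes a square root of $n_j$. Given
$\|g\|_\infty\le1$, let $a:=T_\sigma g$. Lemma~\ref{lem:l4} gives $P$ of degree at
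most $d/2$ with $\|a-P\|_4\le e^{-\Lambda}$. Then
\[
\|a^2-P^2\|_2\le\|a-P\|_4\,\|a+P\|_4\le3e^{-\Lambda}.
\]
On functions of degree at most $d$, the functional $\Phi_j$ is an expectation under
a genuine probability distribution, so $\Phi_j(P)^2\le\Phi_j(P^2)$. Put
$\xi:=e^{-\Lambda/2}$. Since $\|a^2\|_\infty\le1$,
\[
\Phi_{j+1}(g)=\Phi_j(a)\le\xi+\sqrt{\Phi_j(a^2)+3\xi}
\le\xi+\sqrt{n_j+3\xi}\le e^{3\xi}\sqrt{n_j}.
\]
Thus $\ln n_{j+1}\le\frac12\ln n_j+3\xi$, and so
$\ln n_k\le2^{-k-1}\Lambda+6\xi\le1/50$. But the definition of $A$ gives
$n_k\ge\Phi_k(1-f)>1+1/25$, a contradiction.
\end{proof}

\subsection{A certificate of soundness}

We append the verifier's decision to each transcript $\tau$, and write
$\acc(\tau)\in\bits$ for it.

\begin{lemma}\label{lem:flat}
For every input $y$ there are numbers $W(\tau,y)\in[\acc(\tau),1]$, indexed by the
complete transcripts that can occur on $y$, such that $\E_\tau W(\tau,y)=\val(y)$
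against \emph{every} prover.
\end{lemma}

\begin{proof}
Given a partial transcript, the conditional law of the verifier's next message does
not depend on the prover's strategy. Let $v(\tau)$ be the largest conditional
acceptance probability given the partial transcript $\tau$. We define $W$ from the
root down, maintaining $v\le W\le1$. At the root, set $W:=\val(y)$. When the prover
speaks, leave $W$ unchanged; the value $v$ cannot increase. When the verifier sends
$b$ after $\tau$, set
\[
1-W(\tau b):=\big(1-v(\tau b)\big)\,\frac{1-W(\tau)}{1-v(\tau)},
\]
reading $0/0$ as $0$. The fraction lies in $[0,1]$, so the invariant is preserved.
The conditional mean of $v(\tau b)$ is $v(\tau)$, so that of $W(\tau b)$ is
$W(\tau)$. Hence $W$ is a martingale against every prover.
\end{proof}

Let $\val_\gamma(x)$ be the largest acceptance probability when the verifier's input
is a $\gamma$-noisy copy of $x$ and the prover knows only $x$.

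\begin{theorem}[Fooling with hidden noise]\label{thm:noise}
Let $V$ make $q$ queries to $\Sigma^n$ and use $c$ bits of communication. Put
$B:=c+q\log|\Sigma|$ and let $\gamma\in(0,1]$. If $X$ is $t$-wise independent with
$t\ge CB\big(\log(2B)/\gamma\big)^{3/2}$, then
\[
\E\val_\gamma(X)\le\E\val(U)+1/20 .
\]
\end{theorem}

\begin{proof}
Let $\Lambda:=2B+20$ and take $d$ from Lemma~\ref{lem:pos}, so that $t\ge2(d+q)$.
Define the linear operator $Kg:=(T_\gamma g)^{\le d+q}$. For each $x$, fix a
deterministic prover $\pi_x$ attaining $\val_\gamma(x)$. Let $A_x(y)$ be the
probability that $\pi_x$ makes $V$ accept on input $y$. The function $A_x$ has
degree at most $q$, so $KA_x(x)=T_\gamma A_x(x)=\val_\gamma(x)$. By
Fact~\ref{fact:ind}, $\E(K\val)(X)=\E\val(U)$. It therefore suffices to prove
\begin{equation}\label{eq:goal}
\E_{x\sim X}K(\val-A_x)(x)\ge-1/20 .
\end{equation}

By Lemma~\ref{lem:flat}, $\val(y)-A_x(y)$ is the average over the verifier's coins
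of $W(\tau,y)-\acc(\tau)$, where $\tau$ is the transcript of $\pi_x$ on $y$. Fix the
coins, and call this difference $G_x(y)$. We prove \eqref{eq:goal} with $G_x$ in
place of $\val-A_x$.

A \emph{view} $u$ consists of the prover's messages and the answers to the queries.
There are at most $2^B$ views. Each determines a transcript $\tau_u$, a queried set
$S_u$, and the indicator $I_u(y)$ that $y$ gives those answers on $S_u$. Let
$f_u(y)\in[0,1]$ be $W(\tau_u,\cdot)-\acc(\tau_u)$, evaluated at $y$ with those
answers substituted. So $f_u$ does not depend on the coordinates in $S_u$. If
$\mathcal V(x)$ is the set of views consistent with $\pi_x$, then
\[
G_x=\sum_{u\in\mathcal V(x)}I_uf_u,\qquad\sum_{u\in\mathcal V(x)}I_u=1 .
\]
Put $w_u:=T_\gamma I_u$. This function takes values in $[0,1]$, has degree at most
$q$, and satisfies $\sum_{u\in\mathcal V(x)}w_u=1$. Since $I_u$ and $f_u$ depend on
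disjoint coordinates, $T_\gamma(I_uf_u)=w_u\,T_\gamma f_u$. Hence
\[
K(I_uf_u)=w_u\,(T_\gamma f_u)^{\le d}+e_u,\qquad
e_u:=\big(w_u\,(T_\gamma f_u)^{>d}\big)^{\le d+q}.
\]
We have $\|e_u\|_2\le e^{-\gamma d}\le e^{-\Lambda}$, so
$\E|e_u(X)|\le e^{-\Lambda}$ by Fact~\ref{fact:ind}. For every $x$,
\[
KG_x(x)\ge-\frac1{25}-\sum_{\text{all }u}
\Big(\max\big\{0,-(T_\gamma f_u)^{\le d}(x)-\tfrac1{25}\big\}+|e_u(x)|\Big).
\]
By Lemma~\ref{lem:pos}, the sum has mean at most $2^{B+1}e^{-\Lambda/2}<1/100$ under
$X$. This proves \eqref{eq:goal}.
\end{proof}

\subsection{Optimality for each proximity parameter}

\begin{proof}[Proof of Theorem~\ref{thm:any}]
Take $\gamma:=1/(20q)$ and let the prover play optimally for $x$. The executions on
$x$ and on a noisy copy agree unless one of the coordinates queried on $x$ is
resampled. So $\val(x)\le\val_\gamma(x)+1/20$. Now apply Theorem~\ref{thm:noise}.
\end{proof}

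\begin{proof}[Proof of Theorem~\ref{thm:eps}]
We may assume that $c,q\le n$ and that $m$ exceeds a large constant. A \emph{pad}
consists of a uniformly random special position in each block, and uniformly random
bits in all other positions. A pad and a string $z\in\bits^m$ determine a unique $x$
with $z(x)=z$. For each pad, let $V'$ be the verifier that has input $z$ and runs the
given IPP on $x$, but rejects if more than $q':=\lceil20q/b\rceil=O(\bar q)$ special
positions are queried. Then $V'$ makes at most $q'$ queries to $z$.

If $z$ is at distance more than $m/10$ from $\mathcal C_m$, then $\val'(z)\le1/3$
for every pad. Now let $z\in\mathcal C_m$. Over the choice of pad, $x$ is
independent of the special positions. When the prover plays optimally for $x$, the
expected number of special positions queried is thus at most $q/b$. By Markov's
inequality, $\val'(z)$ has mean at least $2/3-1/20$ over the pad.

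Let $X$ be uniform on $\mathcal C_m$. By averaging, some pad has
$\E\val'(X)\ge2/3-1/20$, while $\E\val'(U)\le1/3+2^{-0.03m}$. These differ by more
than $1/10$. Theorem~\ref{thm:any} therefore gives
\[
C(c+q')\big(q'\log(c+q')\big)^{3/2}>2^{w-1}=\Omega(\eps n/\log n). \qedhere
\]
\end{proof}

\section{Application to Verifying Distributions}\label{sec:dist}

A verifier with $s$ samples can be simulated with $s$ queries. The gain over
Theorem~\ref{thm:any} is that samples cannot detect noise of rate about
$\sqrt N/s$, which is much larger than $1/s$.

\subsection{The property}

Fix $\zeta:=\alpha/2$, $\ell:=\lceil2/\zeta^2\rceil$,
$h:=\lceil2\ell/\zeta\rceil$ and $\kappa:=\zeta/(4h)$. Let $Q$ be a large prime.
Alon, Goldreich, H\aa stad and Peralta \cite{AGHP92} give an explicit map
$\varphi:\F_Q\to\{\pm1\}^b$, with $b=O(\log^2Q)$, such that
$|\langle\varphi(a),\varphi(a')\rangle|\le\zeta^2b/2$ for $a\ne a'$. We apply
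$\varphi$ to words one symbol at a time. Let $\mathcal C\subseteq\F_Q^Q$ be the
Reed--Solomon code of dimension $\lfloor\kappa Q\rfloor$.

Take $N=2Qb$; other domain sizes are handled by adding unused elements. For
$u\in[-1,1]^{Q\times b}$, define a distribution on $\F_Q\times[b]\times\{\pm\}$ by
$P_u(i,j,\pm):=(1\pm u_{ij})/N$, as in Paninski's construction \cite{Pan08}. The
property is
\[
\Pi:=\{P_{\varphi(x)/2}:x\in\mathcal C\}.
\]

\begin{lemma}\label{lem:approx}
The distance of an explicit distribution from $\Pi$ can be approximated within
$\alpha$ in logspace-uniform $\NC$.
\end{lemma}

\begin{proof}
The distance to $P_{\varphi(x)/2}$ has the form $A-S(x)$, where
$S(x)=\frac1Q\sum_is_i(x_i)$ and $s_i(a)=\langle g_i,\varphi(a)\rangle/b$. The
number $A$ and the vectors $g_i\in[-1,1]^b$ are read off from the input. Let
$L_i:=\{a:|s_i(a)|\ge\zeta\}$. Cauchy--Schwarz, applied to $g_i$ and a signed sum of
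the vectors $\varphi(a)$ for $a\in L_i$, gives
$\zeta^2|L_i|^2\le|L_i|+\zeta^2|L_i|^2/2$. So $|L_i|\le\ell$.

Call a codeword \emph{listed} if $x_i\in L_i$ for at least $\zeta Q$ indices $i$.
Unlisted codewords have $S(x)\le2\zeta$. The average of $S$ over $\mathcal C$ is at
least $-\zeta-\ell/Q\ge-2\zeta$. Hence the maximum of $0$ and the scores of the
listed codewords is within $2\zeta=\alpha$ of $\max_{\mathcal C}S$.

We find the listed codewords by Sudan's algorithm \cite{Sud97}. Solve a linear
system for a nonzero $G(Z,Y)$, of degree at most $\zeta Q/2$ in $Z$ and at most $h$
in $Y$, that vanishes at all $(i,a)$ with $a\in L_i$. If $f$ is a listed polynomial,
then $G(Z,f(Z))$ has degree at most $3\zeta Q/4$ and at least $\zeta Q$ roots, so it
is zero. As $Q>h$, the polynomial $f$ is a simple root of $\partial_Y^jG$ for some
$j<h$. The nonzero polynomial $(\partial_Y^{j+1}G)(Z,f(Z))$ has degree less than $Q$,
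so it is nonzero at some $i\in\F_Q$. Try all triples $(j,i,f(i))$ in parallel, and
recover $f$ by $O(\log Q)$ steps of Newton iteration on power series. All of these
operations are in logspace-uniform $\NC$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
We may assume $s\le Q/3$ and $c\le N$, since otherwise the bound holds trivially. Set
\[
\gamma:=\frac{\sqrt Q}{100s},\qquad\nu:=e^{-\gamma},\qquad
\psi(a):=\frac{\varphi(a)-(1-\nu)\bar\varphi}{2\nu},
\]
where $\bar\varphi$ is the average of $\varphi$. Each entry of $\psi(a)$ has absolute
value between $1/2$ and $1$, and has the same sign as the corresponding entry of
$\varphi(a)$. Let $V$ be the verifier with input $y\in\F_Q^Q$ that runs the given
protocol on samples from $P_{\psi(y)}$. Each sample costs one query.

\textbf{Uniform inputs.} Except with probability
$Q^{\kappa Q}2^QQ^{-Q/2}=o(1)$, a uniform $y$ differs from every $x\in\mathcal C$ in
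at least $Q/2$ symbols. Each such symbol contributes at least $b/4$ entries at which
$\psi(y)$ and $\varphi(x)/2$ differ by at least $1$. So the distance from
$P_{\psi(y)}$ to $\Pi$ is at least $(Qb/8)/N=1/16$. By soundness,
$\E\val(U)\le1/3+o(1)$.

\textbf{Noisy codewords.} Fix $x\in\mathcal C$, and let $y,y'$ be independent
$\gamma$-noisy copies of $x$. Put $\Delta_i:=\psi(y_i)-\varphi(x_i)/2$, and define
$\Delta_i'$ from $y'$ in the same way. By the choice of $\psi$, $\E\Delta_i=0$. We
always have $\|\Delta_i\|_\infty\le3/2$, and $\|\Delta_i\|_\infty\le3\gamma/2$ if
coordinate $i$ is not resampled. Hence $\E\|\Delta_i\|_\infty^2\le3\gamma$. The
variables $Z_i:=\langle\Delta_i,\Delta_i'\rangle/b$ are therefore independent and
centered, with $|Z_i|\le9/4$ and $\E Z_i^2\le9\gamma^2$. Expanding the
$\chi^2$-divergence gives
\[
1+\chi^2\Big(\E_yP_{\psi(y)}^{\otimes s}\,\Big\|\,P_{\varphi(x)/2}^{\otimes s}\Big)
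=\E\Big(1+\frac4{3Q}\sum_iZ_i\Big)^s
\le\prod_i\E e^{4sZ_i/(3Q)}\le e^{16s^2\gamma^2/Q}.
\]
The last step uses $e^a\le1+a+a^2$ for $|a|\le1$. So the two laws of the sample are
within total variation distance $0.03$. The honest prover for $P_{\varphi(x)/2}$ thus
shows that $\val_\gamma(x)\ge2/3-0.03$.

\textbf{Conclusion.} A uniform codeword is $\lfloor\kappa Q\rfloor$-wise independent,
and the two values above differ by more than $1/20$. By Theorem~\ref{thm:noise},
$(c+s\log Q)(\log N/\gamma)^{3/2}=\Omega(Q)$. Since $Q=\tOm(N)$ and
$1/\gamma=\tO(s/\sqrt N)$, this is the stated bound. Lemma~\ref{lem:approx} gives the
remaining assertion.
\end{proof}

\begin{thebibliography}{AGHP92}
\small

\bibitem[AA15]{AA15} S. Aaronson and A. Ambainis. Forrelation: a problem that
optimally separates quantum from classical computing. \emph{STOC}, 2015.

\bibitem[AGHP92]{AGHP92} N. Alon, O. Goldreich, J. H\aa stad and R. Peralta. Simple
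constructions of almost $k$-wise independent random variables. \emph{Random
Structures \& Algorithms}, 1992.

\bibitem[Baz09]{Baz09} L. Bazzi. Polylogarithmic independence can fool DNF formulas.
\emph{SIAM J. Comput.}, 2009.

\bibitem[BDF26]{BDF26} M. Bun, R. Desai and R. Ferreira Pinto Jr. Testing
distributions against bounded distinguishers. arXiv:2607.15645, 2026.

\bibitem[BHN+26]{BHN26} A. Bouland, A. Huang, A. Natarajan, I. Shalit and A. Tal.
$\mathsf{BQP}\subseteq\mathsf{IP}$ does not relativize. arXiv:2609.25680, 2026.

\bibitem[Bra10]{Bra10} M. Braverman. Polylogarithmic independence fools
$\mathsf{AC}^0$ circuits. \emph{J. ACM}, 2010.

\bibitem[BSS10]{BSS10} D. Brown, J. Smith and P. Sun. Information relaxations and
duality in stochastic dynamic programs. \emph{Operations Research}, 2010.

\bibitem[CG18]{CG18} A. Chiesa and T. Gur. Proofs of proximity for distribution
testing. \emph{ITCS}, 2018.

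\bibitem[EI20]{EI20} A. Eskenazis and P. Ivanisvili. Polynomial inequalities on the
Hamming cube. \emph{Probab. Theory Related Fields}, 2020.

\bibitem[EKR04]{EKR04} F. Erg\"un, R. Kumar and R. Rubinfeld. Fast approximate
probabilistically checkable proofs. \emph{Information and Computation}, 2004.

\bibitem[FK97]{FK97} U. Feige and J. Kilian. Making games short. \emph{STOC}, 1997.

\bibitem[GR17]{GR17} T. Gur and R. D. Rothblum. A hierarchy theorem for interactive
proofs of proximity. \emph{ITCS}, 2017.

\bibitem[GS86]{GS86} S. Goldwasser and M. Sipser. Private coins versus public coins
in interactive proof systems. \emph{STOC}, 1986.

\bibitem[H\aa s86]{Has86} J. H\aa stad. Almost optimal lower bounds for small depth
circuits. \emph{STOC}, 1986.

\bibitem[HLV18]{HLV18} E. Haramaty, C. H. Lee and E. Viola. Bounded independence
plus noise fools products. \emph{SIAM J. Comput.}, 2018.

\bibitem[HR22]{HR22} T. Herman and G. N. Rothblum. Verifying the unseen: interactive
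proofs for label-invariant distribution properties. \emph{STOC}, 2022.

\bibitem[HR24]{HR24} T. Herman and G. N. Rothblum. Interactive proofs for general
distribution properties. \emph{FOCS}, 2024. ECCC TR24-094.

\bibitem[HR25]{HR25} T. Herman and G. N. Rothblum. How to verify any (reasonable)
distribution property: computationally sound argument systems for distributions.
\emph{ICLR}, 2025.

\bibitem[KR15]{KR15} Y. T. Kalai and R. D. Rothblum. Arguments of proximity.
\emph{CRYPTO}, 2015.

\bibitem[KW93]{KW93} M. Karchmer and A. Wigderson. On span programs. \emph{Structure
in Complexity Theory}, 1993.

\bibitem[LMN93]{LMN93} N. Linial, Y. Mansour and N. Nisan. Constant depth circuits,
Fourier transform, and learnability. \emph{J. ACM}, 1993.

\bibitem[LP95]{LP95} V. Liskevich and M. Perelmuter. Analyticity of submarkovian
semigroups. \emph{Proc. Amer. Math. Soc.}, 1995.

\bibitem[MN14]{MN14} M. Mendel and A. Naor. Nonlinear spectral calculus and
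super-expanders. \emph{Publ. Math. IH\'ES}, 2014.

\bibitem[New91]{New91} I. Newman. Private vs.\ common random bits in communication
complexity. \emph{Inform. Process. Lett.}, 1991.

\bibitem[Pan08]{Pan08} L. Paninski. A coincidence-based test for uniformity given
very sparsely sampled discrete data. \emph{IEEE Trans. Inf. Theory}, 2008.

\bibitem[PP24]{PP24} J. Park and H. T. Pham. A proof of the Kahn--Kalai conjecture.
\emph{J. Amer. Math. Soc.}, 2024.

\bibitem[Raz95]{Raz95} A. Razborov. Bounded arithmetic and lower bounds in Boolean
complexity. \emph{Feasible Mathematics II}, 1995.

\bibitem[Raz09]{Raz09} A. Razborov. A simple proof of Bazzi's theorem. \emph{ACM
Trans. Comput. Theory}, 2009.

\bibitem[RR20]{RR20} G. N. Rothblum and R. D. Rothblum. Batch verification and
proofs of proximity with polylog overhead. \emph{TCC}, 2020.

\bibitem[RVW13]{RVW13} G. N. Rothblum, S. Vadhan and A. Wigderson. Interactive
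proofs of proximity: delegating computation in sublinear time. \emph{STOC}, 2013.

\bibitem[Sud97]{Sud97} M. Sudan. Decoding of Reed Solomon codes beyond the
error-correction bound. \emph{J. Complexity}, 1997.

\bibitem[Woo26]{Woo26} K. Wood. Quantum interactive proofs of proximity.
arXiv:2611.08858, 2026.

\end{thebibliography}

\end{document}
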